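\documentclass[11pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\LL}{\mathcal L}
\newcommand{\Tr}{\mathcal T}
\newcommand{\EE}{\mathcal E}
\newcommand{\VV}{\mathcal V}
\newcommand{\DD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{H\"older and Lipschitz estimates for local and fractional kinetic $p$-Laplace equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

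\begin{document}
\maketitle

\begin{abstract}
We prove that bounded weak solutions of
$\partial_tu+v\cdot\nabla_xu+(-\Delta_p)^s_vu=f$ with bounded $f$ are locally
H\"older continuous in all variables, for every $1<p<\infty$ and $0<s\le1$.
If $sp>p-1$, they are Lipschitz in the velocity. For the local equation,
$s=1$, they are Lipschitz with respect to the kinetic distance. If $sp<p-1$,
we obtain the exponents $sp/(p-1)$ in the velocity and $sp/(sp+p-1)$ in the
position, and we show that both are optimal.
\end{abstract}

\section{Introduction and main results}

We study the kinetic $p$-Laplace equation
\begin{equation}\label{eq:main}
 \partial_tu+v\cdot\nabla_xu+\LL u=f\quad\text{in }Q_1,
 \qquad Q_r=(-r,r)\times B_r\times B_r\subset\R\times\R^n\times\R^n,
\end{equation}
where $n\ge1$, $1<p<\infty$ and $0<s\le1$. The operator $\LL$ acts on the
velocity $v$ only. For $s=1$ it is $-\Delta_p$. For $s<1$ it is
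\[
 \LL u(v)=\operatorname{PV}\int_{\R^n}J\bigl(u(v)-u(v+z)\bigr)K(z)\dd z,
 \qquad J(a)=|a|^{p-2}a,
\]
where $K$ is measurable, even, and satisfies
$\Lambda^{-1}\le|z|^{n+sp}K(z)\le\Lambda$.

For $p=2$, H\"older continuity is known even with rough coefficients. It was
proved by Wang and Zhang \cite{WZ} and by Golse, Imbert, Mouhot and Vasseur
\cite{GIMV} when $s=1$, and by Imbert and Silvestre \cite{IS} when $s<1$.
Garain and Nystr\"om \cite{GN} treated nonlinear fluxes of linear growth, and
Hao and Zhang \cite{HZ} recently treated equations in nondivergence form.
These theorems require the diffusion in $v$ to be uniformly elliptic. For
$p\ne2$, the interior pointwise estimates that we know of concern local
boundedness; see Anceschi and Piccinini \cite{AP} for the nonlocal equation and
Dietert, Niebel and Zacher \cite{DNZ} for the local one. To our knowledge, it
has remained open whether bounded solutions of \eqref{eq:main} are continuous
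when $p\ne2$, even for $s=1$ and $f=0$.

Much more is known for solutions that do not depend on $x$. The method of Ishii
and Lions \cite{IL} gives Lipschitz bounds for the parabolic $p$-Laplacian
\cite{IJS}. Biswas and Topp \cite{BT} adapted it to the fractional
$p$-Laplacian, and Jesus, Sobral and Urbano \cite{JSU} and Prasad \cite{Pr}
extended their work to the evolution equation. Very recently, Xiao \cite{X}
determined the sharp modulus of continuity at the order $sp=p-1$ by pairing each
displacement with its reflection. None of these results applies to
\eqref{eq:main}, since there is no diffusion in $x$ and $v\cdot\nabla_xu$ is not
a bounded source.

Our main result establishes continuity for all $p$ and $s$, with explicit
exponents. We consider exponents $\beta$ of two kinds:
\[
 \text{(H)}\quad 0<\beta<1\ \text{ and }\ \beta\le\frac{sp}{p-1};
 \qquad\qquad
 \text{(L)}\quad \beta=1\ \text{ and }\ sp>p-1 .
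\]
We set $\alpha=sp-\beta(p-2)$, so that $\alpha\ge\beta$. An oscillation of size
$r^\beta$ at velocity scale $r$ has time scale $r^\alpha$ and position scale
$r^{1+\alpha}$.

\begin{theorem}\label{thm:main}
Let $1<p<\infty$ and $0<s\le1$. Let $u$ be a bounded weak solution of
\eqref{eq:main} with $|u|\le M$ and $|f|\le M$, and let $\beta$ satisfy
\textup{(H)} or \textup{(L)}. Then $u$ has a continuous representative in
$Q_{1/2}$, and there
\begin{equation}\label{eq:space}
 |u(t,x,v)-u(t,x',v')|\le C\bigl(|x-x'|^{\frac\beta{1+\alpha}}+|v-v'|^\beta\bigr).
\end{equation}
If $\beta(p-1)<sp$, then also
\begin{equation}\label{eq:full}
 |u(t,x,v)-u(t',x',v')|\le C\bigl(|t-t'|^{\frac\beta\alpha}
 +|x-x'-(t-t')v'|^{\frac\beta{1+\alpha}}+|v-v'|^\beta\bigr).
\end{equation}
The constant $C$ depends only on $n,p,s,\Lambda,\beta$ and $M$.
\end{theorem}

For $s=1$, condition (L) holds with $\alpha=2$ for every $p$. This gives the
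following gradient bound.

\begin{corollary}
Let $1<p<\infty$, and let $u$ be a bounded weak solution of
$\partial_tu+v\cdot\nabla_xu=\operatorname{div}_v(|\nabla_vu|^{p-2}\nabla_vu)+f$
in $Q_1$, with $f$ bounded. Then $\nabla_vu\in L^\infty(Q_{1/2})$, and in $Q_{1/2}$
\[
 |u(t,x,v)-u(t',x',v')|\le C\bigl(|t-t'|^{1/2}+|x-x'-(t-t')v'|^{1/3}+|v-v'|\bigr).
\]
\end{corollary}

For $sp<p-1$, the theorem includes the endpoint $\beta=\alpha=sp/(p-1)$, and
this endpoint is optimal in both variables.

\begin{theorem}\label{thm:sharp}
Let $sp<p-1$ and $\beta=sp/(p-1)$. For every $\beta'\in(\beta,1)$ there are a
bounded $f$ and a bounded weak solution of \eqref{eq:main} such that, in $Q_1$,
\[
 u(t,0,v)=|v|^{\beta'},\qquad u(t,x,0)=|x|^{\beta'/(1+\beta)} .
\]
\end{theorem}

At $sp=p-1$, Theorem~\ref{thm:main} gives every $\beta<1$. The stationary
solutions of \cite[Theorem~5.1]{X} show that $\beta=1$ fails there. We do not
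determine the sharp logarithmic correction at this order, and we do not claim
optimality for $sp>p-1$. The proof uses translation invariance of $\LL$ and does
not cover measurable coefficients.

We now describe the proof. We double the variables and compare $u$ at
$(t,x,v)$ and $(t,x',v')$. Given a scale $\lambda$ and a time
$T\approx\lambda^\alpha$, we apply a concave profile to the modified relative
velocity
\[
 v-v'-\frac{x-x'}{T}.
\]
If this vector is not small, we reflect displacements across the hyperplane
orthogonal to it and compare the two crossed pairs. As in
\cite[Lemma~3.1]{X}, their sum produces a one-dimensional second difference of
the profile on a cone of fixed aperture. This gain dominates the transport term.
If the vector is small, the two backward characteristics approach each other,
and the transport term itself gives the gain. Alternating between reflected and
parallel motion is a known device for coupling linear kinetic diffusions; see
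Ben Arous, Cranston and Kendall \cite{BCK}. A modified velocity with fixed $T$
is used by Eberle, Guillin and Zimmer \cite{EGZ}.

Two further devices are needed. First, we include $\lambda$ among the
maximization variables. Stationarity in $\lambda$ then forces one of the two
gains to be present at the correct scale. Second, when transport gives the gain,
the velocity gradient may vanish, and for $p<2$ the operator can be singular
there. We therefore place the profile and the cutoff on two auxiliary
velocities. The solution is then touched by high powers of a distance, which are
the test functions used for singular equations in \cite{OS,KKL}. Our treatment
of the cutoff, including the use of a H\"older bound to reach the Lipschitz
bound, follows \cite{BT}.

Section~\ref{sec:prelim} approximates weak solutions by continuous functions that
satisfy viscosity inequalities. Section~\ref{sec:max} estimates the transport and
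diffusion terms at a positive maximum. Theorem~\ref{thm:main} is proved in
Section~\ref{sec:proofs}, and Theorem~\ref{thm:sharp} in Section~\ref{sec:sharp}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and elementary inequalities}

We write $Z=(t,x,v)$, $Z+z=(t,x,v+z)$ and $\Tr=\partial_t+v\cdot\nabla_x$.
For $s<1$, $\LL_\delta$ denotes the integral defining $\LL$, restricted to
$|z|\ge\delta$. Unless stated otherwise, $c,C>0$ depend only on
$n,p,s,\Lambda,\beta,M$. We fix
\[
 p_*=\min\{1,p-1\},\qquad k=1+\frac2{p_*},
\]
so that $k\ge3$ and $(k-1)(p-1)\ge2$. We use the standard inequalities
\begin{align}
 |J(a+b)-J(a)|&\le C|b|(|a|+|b|)^{p-2},\label{eq:J1}\\
 |J(a)-J(b)|&\le CB^{p-1-p_*}|a-b|^{p_*}\qquad(|a|,|b|\le B).\label{eq:J2}
\end{align}
The next lemma is a variant of \cite[Lemma~2.2]{X}.

\begin{lemma}\label{lem:mono}
Let $B>0$ and $0<\gamma\le1$. If $a\ge-B$, $b\le B$ and $a-b\ge\gamma B$, then
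$J(a)-J(b)\ge c\gamma^pB^{p-1}$.
\end{lemma}
\begin{proof}
The interval $[b,a]$ meets $[-B,B]$, so it contains an interval of length
$\gamma B$ inside $[-2B,2B]$. At least half of the latter lies in
$\{\gamma B/4\le|\tau|\le2B\}$, where $J'(\tau)\ge c\gamma^{p-1}B^{p-2}$.
\end{proof}

\begin{lemma}\label{lem:flat}
Let $s<1$, $A\ge0$, $|w|\le\ell$ and $0<\delta'<\delta\le\ell$. Then
\[
 \left|\int_{\delta'\le|z|<\delta}J\bigl(A|w|^k-A|w+z|^k\bigr)K(z)\dd z\right|
 \le CA^{p-1}\ell^{k(p-1)-p}\,\delta^{p-sp}.
\]
If $\varphi$ is $C^2$ near $Z_0$ and $\nabla_v\varphi(Z_0)\ne0$, the corresponding
integral of $J(\varphi(Z)-\varphi(Z+z))$ is $O(\delta^{p-sp})$, uniformly in
$\delta'$ and in $Z$ near $Z_0$.
\end{lemma}
\begin{proof}
Take $A=1$. On $|z|\le|w|/2$ we subtract the odd function
$J(-k|w|^{k-2}w\cdot z)$. By \eqref{eq:J1}, the remainder is at most
$C|w|^{k(p-1)-p}|z|^p\,\Theta(z)$, where $\Theta=1$ if $p\ge2$ and
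$\Theta=(|w\cdot z|/(|w||z|))^{p-2}$ if $p<2$. Since $p>1$, the function $\Theta$
is integrable on the unit sphere. On $|z|>|w|/2$ we have
$|J(|w|^k-|w+z|^k)|\le C|z|^{k(p-1)}\le C\ell^{k(p-1)-p}|z|^p$.
Integration gives the first claim. The second follows by subtracting
$J(-\nabla_v\varphi(Z)\cdot z)$ in the same way.
\end{proof}

For $s=1$ we use instead the identity
\begin{equation}\label{eq:flatlocal}
 \Delta_p(A|w|^k)=C(n,p)\,A^{p-1}|w|^{(k-1)(p-1)-1}.
\end{equation}

\subsection{Weak solutions}

For functions of $v$, set
$\EE(u,\varphi)=\int|\nabla u|^{p-2}\nabla u\cdot\nabla\varphi\dd v$ if $s=1$, and
\[
 \EE(u,\varphi)=\frac12\iint J\bigl(u(v)-u(v+z)\bigr)
 \bigl(\varphi(v)-\varphi(v+z)\bigr)K(z)\dd z\dd v\qquad\text{if }s<1 .
\]

\begin{definition}
A bounded weak solution of \eqref{eq:main} is a function
$u\in L^p((-1,1)\times B_1;W^{s,p}(B_1))$ that is bounded on $Q_1$ if $s=1$,
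is defined and bounded on $(-1,1)\times B_1\times\R^n$ if $s<1$, and satisfies
\[
 -\int u\,\Tr\varphi\dd Z+\iint\EE(u,\varphi)\dd x\dd t=\int f\varphi\dd Z
 \qquad\text{for all }\varphi\in C_c^\infty(Q_1).
\]
The bound $|u|\le M$ refers to the same set.
\end{definition}

\subsection{Approximation by viscosity solutions}

Weak solutions are not known in advance to be continuous. We therefore
approximate them by continuous solutions of a double obstacle problem.

A function $\varphi$ of class $C^2$ near $Z_0$ is \emph{admissible} if
$\nabla_v\varphi(Z_0)\ne0$, or if
$\varphi=\varphi_0(t,x)+A|v-\varphi_1(t,x)|^k$ with $A\ge0$ and
$\varphi_0,\varphi_1\in C^2$.

\begin{definition}\label{def:S}
The class $\mathcal S(M')$ consists of the continuous functions
$u:(-1,1)\times\R^{2n}\to[-M,M]$ such that both $u$ and $-u$ have the following
property. Suppose that $Z_0\in Q_{3/4}$, $u(Z_0)>-M$, $\varphi$ is admissible,
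and $u-\varphi$ has a local maximum at $Z_0$. Then
\begin{equation}\label{eq:visc}
 \begin{aligned}
 \Tr\varphi(Z_0)+\liminf_{\delta\to0}\LL_\delta u(Z_0)&\le M'&&\text{if }s<1,\\
 \Tr\varphi(Z_0)-\Delta_p\varphi(Z_0)&\le M'&&\text{if }s=1.
 \end{aligned}
\end{equation}
\end{definition}

\begin{proposition}\label{prop:approx}
Let $u$ be as in Theorem~\ref{thm:main}. There are $M'=M'(n,p,s,\Lambda,M)$ and
$u_j\in\mathcal S(M')$ such that $u_j\to u$ in $L^2(Q_{3/4})$.
\end{proposition}
\begin{proof}
Let $\TT=(\R/4\mathbb Z)^n$ and $\VV=L^p((-1,1)\times\TT;W^{s,p}(\TT))$. For
periodic functions, the $v$-integral in $\EE$ is taken over $\TT$. Then
$\LL:\VV\to\VV^*$ is bounded, continuous and monotone. Choose a smooth periodic
field $\omega$ with $\omega(v)=v$ on $B_1$. In this proof, $\Tr$ means
$\partial_t+\omega(v)\cdot\nabla_x$.

Take $\chi\in C_c^\infty(Q_1)$ with $0\le\chi\le1$ and $\chi=1$ on $Q_{7/8}$. Let
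$\tilde u\in\VV$ be the extension of $\chi u$ that is periodic in $(x,v)$. The
equation gives $\Tr\tilde u=u\Tr\chi+\chi(f-\LL u)\in\VV^*$. Hence
$F=\Tr\tilde u+\LL\tilde u$ belongs to $\VV^*$. In $Q_{13/16}$ we have
$F=f+\LL\tilde u-\LL u$. This is a function bounded by some $M'$, because
$\tilde u$ and $u$ are bounded and agree in $Q_{7/8}$.

Let $F_j$ be mollifications of $F$ in all variables, and let $\hat u_j$ be
mollifications of $\tilde u$ in $(t,x)$ only. For large $j$ we have $|F_j|\le M'$
in $Q_{3/4}$, $|\hat u_j|\le M$ and $\hat u_j(-1)=0$. Mollification in $(t,x)$
commutes with $\Tr$. Therefore
\[
 R_j:=F_j-\Tr\hat u_j-\LL\hat u_j\longrightarrow0\quad\text{in }\VV^*.
\]

\emph{Step 1: construction.} For $h>0$ put
$D_hU(x,v)=h^{-1}\bigl(U(x,v)-U(x-h\omega(v),v)\bigr)$. This operator is bounded
on $L^2(\TT^2)$. The shift preserves measure, so $\int U\,D_hU\ge0$ and
$\int U_+D_hU\ge0$. Let $\mathcal F(U)=\frac1p\int\EE(U,U)\dd x$ if $|U|\le M$
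and this energy is finite, and let $\mathcal F(U)=+\infty$ otherwise. The
functional $\mathcal F$ is convex and lower semicontinuous on $L^2(\TT^2)$.

Gradient flows of such functionals with a Lipschitz perturbation have strong
solutions \cite[Theorem~3.6 and Proposition~3.12]{Br}. Thus there is
$U=U_{j,h}\in H^1(-1,1;L^2(\TT^2))$ with $U(-1)=0$ and $|U|\le M$ such that, for
a.e.\ $t$ and every $\phi$ with $\mathcal F(\phi)<\infty$,
\begin{equation}\label{eq:VI}
 \int_{\TT^2}(\partial_tU+D_hU-F_j)(U-\phi)+\int_\TT\EE(U,U-\phi)\dd x\le0 .
\end{equation}
Moreover, $\norm{\partial_tU}_{L^2}\le\norm{F_j-D_hU}_{L^2}$.

Suppose that $U_1,U_2$ solve \eqref{eq:VI} with zero initial data and with
right-hand sides that differ by at most $\epsilon$. Put
$\vartheta=(U_1-U_2-\epsilon(t+1))_+$. Testing with $U_1-\vartheta$ and
$U_2+\vartheta$ gives $\frac{\mathrm d}{\mathrm dt}\norm{\vartheta}_{L^2}^2\le0$.
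By symmetry, $|U_1-U_2|\le2\epsilon$. Applied to translates in $x$, this shows
that $U$ is Lipschitz in $x$, uniformly in $h$. Translating in $v$ by $z$ changes
$\omega$ by $O(|z|)$, and hence changes the term $D_hU$ by at most $C_j|z|$. So
$U$ is also Lipschitz in $v$, uniformly in $h$.

In particular, $\partial_tU$ is bounded in $L^2$ uniformly in $h$, and the
$U_{j,h}$ are equicontinuous. Let $u_j$ be a uniform limit along a sequence
$h\to0$.

\emph{Step 2: convergence.} Take $\phi=\hat u_j(t)$ in \eqref{eq:VI} and write
$W=U-\hat u_j$. As $h\to0$ we have
$D_h\hat u_j\to\omega\cdot\nabla_x\hat u_j$ uniformly. Thus, for every $\tau$,
\[
 \tfrac12\norm{W(\tau)}_{L^2}^2+\int_{-1}^\tau\!\!\int_\TT
 \bigl[\EE(U,W)-\EE(\hat u_j,W)\bigr]
 \le\norm{R_j}_{\VV^*}\norm{W}_\VV+o(1)\qquad(h\to0).
\]
Young's inequality and $|U|\le M$ show that $\norm{W}_\VV$ is bounded
independently of $j$, once $h$ is small. The bracket is nonnegative. Hence
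$\norm{u_j-\hat u_j}_{L^2}^2\le C\norm{R_j}_{\VV^*}$, and $u_j\to\tilde u$ in
$L^2$.

\emph{Step 3: the viscosity inequalities.} Suppose that \eqref{eq:visc} fails for
$u_j$, $\varphi$ and $Z_0$. We first make the maximum strict. If
$\nabla_v\varphi(Z_0)\ne0$, add $|Z-Z_0|^4$ to $\varphi$. Otherwise add
$|t-t_0|^2+|x-x_0|^2+|v-\varphi_1|^k$. The new function is admissible, and the
left side of \eqref{eq:visc} is unchanged.

Let $s<1$. There is $\epsilon>0$ such that
$\Tr\varphi(Z_0)+\LL_\delta u_j(Z_0)>M'+3\epsilon$ for all small $\delta$. Fix
$\delta$ so small that the maximum is strict on $N=\{|Z-Z_0|\le2\delta\}$, and
that the integrals of Lemma~\ref{lem:flat} for $\varphi$ are at most $\epsilon$
in absolute value on $N$. For small $h$, we then have
\[
 \partial_t\varphi+D_h\varphi+\LL_\delta U>F_j+2\epsilon
\]
in a fixed neighborhood $N'\subset\{|Z-Z_0|<\delta\}$ of $Z_0$.

Take a constant $c_*$ slightly smaller than $(u_j-\varphi)(Z_0)$, and set
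$\vartheta=(U-\varphi-c_*)_+$ on $N$ and $\vartheta=0$ elsewhere. For small $h$,
the function $\vartheta$ is nonzero and supported in $N'$. Also
$U-\vartheta\ge-M$, because $u_j(Z_0)>-M$. We use $\phi=U-\vartheta$ in
\eqref{eq:VI} and integrate in time. We have
\[
 \int\vartheta\,\partial_tU=\int\vartheta\,\partial_t\varphi,\qquad
 \int\vartheta\,D_hU\ge\int\vartheta\,D_h\varphi .
\]
The part of $\EE(U,\vartheta)$ with $|z|\ge\delta$ equals
$\int\vartheta\,\LL_\delta U\dd v$. By monotonicity of $J$, the part with
$|z|<\delta$ is at least the same part of $\EE(\varphi,\vartheta)$, and this is
at least $-\epsilon\int\vartheta\dd v$. Hence $\epsilon\int\vartheta\le0$, a
contradiction.

For $s=1$, the function $\Delta_p\varphi$ is continuous near $Z_0$ (see
\eqref{eq:flatlocal}), and
$\EE(U,\vartheta)\ge-\int\vartheta\,\Delta_p\varphi\dd v$. The same argument
applies. Finally, $-U$ solves \eqref{eq:VI} with right-hand side $-F_j$, which
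gives the inequalities for $-u_j$.
\end{proof}

\section{Estimates at a positive maximum}\label{sec:max}

Fix $u\in\mathcal S(M')$, an exponent $\beta$ satisfying (H) or (L), and radii
$1/2<\varrho'<\varrho<3/4$. Constants may depend on these radii. In case (L) we
also assume that
\begin{equation}\label{eq:prior}
 |u(t,x,v)-u(t,x',v')|\le C(|x-x'|+|v-v'|)^{\kappa_0}\quad\text{in }Q_\varrho
\end{equation}
for some $\kappa_0=\kappa_0(p,s)\in(0,1)$. This will follow from case (H).

\subsection{The test function}

Let $\sigma=p_*(1-s)/3$ if $s<1$, and $\sigma=p_*/8$ if $s=1$. In case (H), put
$\kappa=\theta=0$. In case (L), fix $0<\kappa\le\kappa_0/3$ with
$\kappa p_*<sp-p+1$, and then fix $0<\theta<1/2$ so small that
\begin{equation}\label{eq:theta}
 (2p+1)\theta\le\kappa\sigma,\qquad
 \alpha_\theta:=\alpha+\theta(\alpha-\beta-2p)>\mu(2-p)_+,
 \qquad\text{where }\mu:=\beta+\theta .
\end{equation}
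This is possible because $\alpha>\beta(2-p)_+$. In both cases \eqref{eq:theta}
holds, and $\alpha_\theta+\theta\le\alpha$.

We use small constants $\eta_1,\eta_2,\eta_3\in(0,1)$ and a large constant $L$,
to be chosen in this order. For $0<\lambda\le1$ define
\[
 \begin{gathered}
 \ell=\lambda^{1+\theta},\qquad m=L\lambda^{\beta-1},\qquad
 \gamma=\lambda^{2\theta},\qquad \eps=\ell^\kappa/L,\\
 D=m^{p-1}\ell^{p-1-sp},\qquad T=\eta_3^{-1}L^{2-p}\lambda^{\alpha_\theta}.
 \end{gathered}
\]
Here $m$ is the slope of the profile, $D$ is the size of the diffusion at scale
$\ell$, and $\eps$ measures the cutoff error. Since either $\theta=0$ or
$\beta=1$, we have
\begin{equation}\label{eq:ident}
 \begin{gathered}
 m\ell=L\lambda^\mu=L\ell^\beta,\qquad D=L^{p-1}\ell^{\beta(p-1)-sp},\qquad
 m\lambda/T=\eta_3\gamma^pD,\\
 \eps^{p_*}D\ge1,\qquad \eps\le\gamma/L,\qquad
 \eps^\sigma\le L^{-\sigma}\lambda^\theta\gamma^p .
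 \end{gathered}
\end{equation}

For $0\le r\le2$, and with $\bar\beta=(1+\beta)/2$, the profile is
\[
 g_\lambda(r)=\lambda^\beta(1+r/\lambda)^{\bar\beta}\quad\text{in case (H)},\qquad
 g_\lambda(r)=4r+\lambda^{1+\theta}-\lambda^{\theta/2}r^{1+\theta/2}\quad\text{in case (L)}.
\]
In both cases $g_\lambda(r)\ge\max\{\lambda^\mu,r^\beta\}$ and
$0<Lg_\lambda'\le4m$. On any range $0<r\le C\lambda$ we also have
\begin{equation}\label{eq:concave}
 Lg_\lambda(r)\le CL\lambda^\beta,\qquad Lg_\lambda'(r)\ge cm,\qquad
 c\,\gamma m/\ell\le-Lg_\lambda''(r)\le Cm/r .
\end{equation}
Finally, $\lambda\partial_\lambda g_\lambda(r)=\lambda^\mu P(r/\lambda)$, where
\[
 P(\tau)=(1+\tau)^{\bar\beta-1}\bigl(\beta-(\bar\beta-\beta)\tau\bigr)
 \quad\text{in case (H)},\qquad
 P(\tau)=1+\theta-\tfrac\theta2\tau^{1+\theta/2}\quad\text{in case (L)}.
\]
Thus $P\le P(0)=\mu$, and $P(\tau)\to-\infty$ as $\tau\to\infty$.

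For $Z,Z'\in\overline Q_\varrho$, auxiliary velocities $q,q'\in\overline B_1$ and
$0<\lambda\le1$, put
\[
 y=\frac{x'-x}{T},\qquad w=v-q+y,\qquad w'=v'-q',\qquad r=|q-q'| .
\]
Then
\begin{equation}\label{eq:relative}
 v-v'=-y+(q-q')+w-w'.
\end{equation}
Define
\[
 \Phi=Lg_\lambda(r)+m\ell\,(E_1+E_2),\qquad
 E_1=\frac{|y|^2}{(\eta_1\ell)^2},\qquad
 E_2=\frac{|w|^k+|w'|^k}{(\eta_2\ell)^k}.
\]
Let $d=(\varrho-\varrho')/4$. The cutoff is
\[
 \psi(t,x,v)=2Md^{-3}\bigl[(|t|-\varrho')_+^3+(|x|-\varrho')_+^3+(|v|-\varrho')_+^3\bigr].
\]
It is $C^2$, vanishes on $Q_{\varrho'}$, is at least $2M$ outside
$Q_{\varrho'+d}$, and satisfies $|\nabla_v\psi|\le C\psi^{2/3}$.

Throughout this section we suppose that
\begin{equation}\label{eq:S}
 S:=\sup_{t=t'}\bigl\{u(Z)-u(Z')-\Phi-\psi(t',x',q')\bigr\}>0 ,
\end{equation}
where the supremum includes $q,q'$ and $\lambda$. By uniform continuity, we can
choose $N_0\ge8M/d^2$ such that
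\begin{equation}\label{eq:timepen}
 |u(t,x,v)-u(t',x,v)|\le S/2+N_0(t-t')^2\quad\text{on }\overline Q_\varrho .
\end{equation}
We now allow $t\ne t'$ and maximize
\[
 u(Z)-u(Z')-\Xi,\qquad \Xi=\Phi+\psi(t',x',q')+N_0(t-t')^2 .
\]

\begin{lemma}\label{lem:location}
The supremum is attained. For large $L$, at a maximum point we have
$T\le C/\eta_3$, $\lambda<d$ and $(t',x',q')\in Q_{\varrho'+d}$. Moreover,
$Z$, $Z'$ and $(t,x,q)$ lie in $Q_{\varrho'+2d}$.
\end{lemma}
\begin{proof}
Consider a maximizing sequence with $\lambda\to0$. Along it $\Phi\le2M$, so
$y,w,w'$ and $x-x'$ tend to zero. Pass to a subsequence with $r\to r_0$. If
$r_0=0$, then \eqref{eq:timepen} bounds the limiting value by $S/2$, which is
impossible. If $r_0>0$, we are in case (L), since otherwise
$g_\lambda(r)\to\infty$. Then $g_\lambda(r)\to4r_0$. At the limiting point
$E_1=E_2=0$, and any $\lambda_0<\min\{r_0,1\}$ gives
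$g_{\lambda_0}(r_0)<4r_0$. This produces a value above the supremum, which is
again impossible. Hence $\lambda$ stays away from zero, and the supremum is
attained.

At a maximum point $\Xi<2M$. This locates $(t',x',q')$ and gives
$|t-t'|<d/2$ and $L\lambda^\mu\le2M$. By \eqref{eq:theta}, $T\le C/\eta_3$.
Furthermore, $Lr^\beta$, $L|y|^2$, $L|w|^k$ and $L|w'|^k$ are at most $2M$. Thus
$\lambda,r,y,w,w'$ and $x-x'$ tend to zero as $L\to\infty$.
\end{proof}

From now on all quantities are evaluated at such a maximum point. Since
$u(Z)>u(Z')$, Definition~\ref{def:S} applies to $u$ at $Z$ and to $-u$ at $Z'$.
With the other variables frozen, $\Xi$ is admissible both as a function of $Z$
and as a function of $Z'$. We write
\[
 \zeta=\nabla_v\Phi,\qquad \zeta'=-\nabla_{v'}\Phi,\qquad
 \DD=(\Tr_Z+\Tr_{Z'})\Phi .
\]
The operator $\Tr_Z+\Tr_{Z'}$ annihilates $(t-t')^2$. Therefore
$(\Tr_Z+\Tr_{Z'})\Xi\ge\DD-C$.

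\subsection{The transport term}

\begin{lemma}\label{lem:transport}
One can fix $\eta_1,\eta_2$, depending only on $p,s,\beta$, so that for large $L$
\begin{equation}\label{eq:sizes}
 |w|,|w'|\le\eta_2\ell,\quad |y|\le C\ell,\quad r\le C\lambda,\quad
 |\zeta|\le4m,\quad \zeta-\zeta'=\nabla_v\psi(t',x',q'),
\end{equation}
and
\begin{equation}\label{eq:transport}
 \DD\ge-C_1\eta_3\gamma^pD\quad\text{always},\qquad
 \DD\ge c_1\eta_3\lambda^\theta\gamma^pD\quad\text{if }r\le\eta_2\ell .
\end{equation}
The constants $C,C_1,c_1$ do not depend on $\eta_3$ or $L$.
\end{lemma}
\begin{proof}
Varying $q$ alone gives $|\zeta|\le4m$. Varying $q$ and $q'$ together gives
$\zeta-\zeta'=\nabla_v\psi$. Hence $|\zeta'|\le5m$ for large $L$. We have
\[
 |\zeta|=\frac{km}{\eta_2}\Bigl(\frac{|w|}{\eta_2\ell}\Bigr)^{k-1},
\]
and the same formula relates $\zeta'$ to $w'$. For $\eta_2\le1/2$ it follows
that $|w|,|w'|\le\eta_2\ell$ and $E_2\le4\eta_2$.

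The derivative of $\Phi$ in $\lambda$ vanishes. Dividing
$\lambda\partial_\lambda\Phi=0$ by $m\ell$, we obtain
\begin{equation}\label{eq:stationary}
 P(r/\lambda)=A_1E_1+A_2E_2+\alpha_\theta\frac{\zeta\cdot y}{m\ell},
 \qquad \frac{|\zeta\cdot y|}{m\ell}\le4\eta_1E_1^{1/2}.
\end{equation}
Here $A_1=2(1+\theta+\alpha_\theta)-\mu$ and $A_2=k(1+\theta)-\mu$ are positive.
Since $P\le\mu$, we get $E_1\le C$. The right side of \eqref{eq:stationary} is
bounded below, so $r\le C\lambda$. This proves \eqref{eq:sizes}.

Next, $(\Tr_Z+\Tr_{Z'})y=-(v-v')/T$, and therefore
\begin{equation}\label{eq:Dformula}
 T\DD=-(v-v')\cdot\Bigl(\zeta+\frac{2m\ell}{(\eta_1\ell)^2}\,y\Bigr).
\end{equation}
By \eqref{eq:relative}, $|v-v'|\le C\lambda$. Thus
$|\DD|\le C\eta_1^{-1}m\lambda/T$. By \eqref{eq:ident}, this is the first
inequality in \eqref{eq:transport}.

Now let $r\le\eta_2\ell$. If $\eta_2$ is small, then $P(r/\lambda)\ge\mu/2$ and
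$A_2E_2\le\mu/4$. Equation \eqref{eq:stationary} gives $E_1\ge c_0^2$, with
$c_0\in(0,1)$ independent of $\eta_1,\eta_2$. We take $\eta_1=c_0/16$ and also
require $\eta_2\le c_0\eta_1/6$. By \eqref{eq:relative},
\[
 |v-v'+y|\le3\eta_2\ell\le|y|/2 .
\]
Hence $(v-v')\cdot y\le-|y|^2/2$ and $|v-v'|\le2|y|$. Now \eqref{eq:Dformula}
gives
\[
 T\DD\ge m\ell\bigl(E_1-8\eta_1E_1^{1/2}\bigr)\ge\tfrac12c_0^2\,m\ell .
\]
Since $m\ell/T=\eta_3\lambda^\theta\gamma^pD$, the proof is complete.
\end{proof}

\subsection{The diffusion terms}

We first estimate the cutoff. In case (L), the bounds \eqref{eq:prior},
\eqref{eq:timepen} and \eqref{eq:sizes} give
\[
 S+\psi(t',x',q')\le u(Z)-u(Z')-N_0(t-t')^2\le S/2+C\lambda^{\kappa_0}.
\]
Here we used $|x-x'|=T|y|$, so $C$ may depend on $\eta_3$. It follows that
$|\nabla_v\psi|\le C\lambda^{2\kappa_0/3}\le C\ell^\kappa$. In case (H) the last
bound is trivial, since $\kappa=0$. Thus, in both cases and for $|z|\le d$,
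\begin{equation}\label{eq:cutoff}
 |\zeta-\zeta'|\le C\eps m,\qquad
 |\psi(t',x',q'+z)-\psi(t',x',q')|\le\Psi(|z|):=C|z|(\ell+|z|)^\kappa .
\end{equation}

\begin{lemma}\label{lem:diffusion}
For large $L$,
\begin{equation}\label{eq:diffusion}
 \DD\le C_2\eps^\sigma D\quad\text{always},\qquad
 \DD\le C_2\eps^\sigma D-c_2\gamma^pD\quad\text{if }r>\eta_2\ell .
\end{equation}
Neither constant depends on $L$, and $c_2>0$ does not depend on $\eta_3$.
\end{lemma}

By \eqref{eq:ident} we have $\eps^\sigma D\ge1$. Bounded terms can therefore be
absorbed into $C_2\eps^\sigma D$. When $r>\eta_2\ell$, we write $e=(q-q')/r$ and
$Rz=z-2(z\cdot e)e$.

\begin{proof}[Proof for $s<1$]
Set $a_z=u(Z)-u(Z+z)$, $b_z=u(Z')-u(Z'+z)$ and $\delta=\eps^{p_*/(3p)}$.

\emph{Small and large displacements.} Moving $v$ alone, or $v'$ alone, gives
\[
 a_z\ge A|w|^k-A|w+z|^k,\qquad -b_z\ge A|w'|^k-A|w'+z|^k,
 \qquad A=\frac{m\ell}{(\eta_2\ell)^k}.
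\]
By Lemma~\ref{lem:flat}, the region $|z|<\delta\ell$ contributes at least
$-C\delta^{p-sp}D=-C\eps^\sigma D$ to each lower limit in \eqref{eq:visc}. The
region $|z|>d$ contributes a bounded amount. Adding the inequalities
\eqref{eq:visc} for $u$ at $Z$ and for $-u$ at $Z'$, we get
\begin{equation}\label{eq:contact}
 \DD+\int_{\delta\ell\le|z|\le d}\bigl[J(a_z)-J(b_z)\bigr]K(z)\dd z\le C\eps^\sigma D .
\end{equation}

\emph{The negative part of the integrand.} Let $|z|\le d$. Moving $v,q,v',q'$ all
by $z$ leaves $\Phi$ unchanged, so
\begin{equation}\label{eq:parallel}
 a_z-b_z\ge-\Psi(|z|).
\end{equation}
Moving only $(v,q)$, or only $(v',q')$, gives for large $L$
\begin{equation}\label{eq:lip}
 a_z\ge-5m|z|,\qquad b_z\le5m|z| .
\end{equation}
We claim that also $a_z\ge-B$ and $b_z\le B$, where $B=CL(\ell+|z|)^\beta$. This
follows from \eqref{eq:lip}, except in case (H) with $|z|>\lambda$. In that case
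we move $v$, or $(v',q')$, by $z$. We also replace $\lambda$ by $|z|$ and choose
the new $q$ so that $w=0$. The new values satisfy $r\le C|z|$ and
$E_1+E_2\le C$, so the new value of $\Phi$ is at most $CL|z|^\beta$. The old
value is nonnegative, and $\psi$ changes by $O(|z|)$. Maximality proves the
claim.

If $a_z<b_z$, both numbers therefore lie in $[-B,B]$. By \eqref{eq:J2} and
\eqref{eq:parallel},
\[
 J(a_z)-J(b_z)\ge-CB^{p-1-p_*}\Psi(|z|)^{p_*}\qquad(|z|\le d).
\]
Put $\nu=\beta(p-1)-sp+\kappa p_*$, so that $-p\le\nu\le0$. For
$\tau\ge\delta\ell$ we have $\ell+\tau\le2\tau/\delta$. Hence the negative part
of the integrand in \eqref{eq:contact} has integral at most
\begin{equation}\label{eq:loss}
 C\delta^{1-p}L^{p-1-p_*}\int_{\delta\ell}^1\tau^{\nu+(1-\beta)p_*-1}\dd\tau
 \le C\delta^{-2p}L^{p-1-p_*}\ell^\nu
 =C\delta^{-2p}\eps^{p_*}D\le C\eps^\sigma D .
\end{equation}
To bound the integral by $C(\delta\ell)^\nu$, we used $\beta<1$ in case (H) and
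$\nu<0$ in case (L). This proves the first inequality in \eqref{eq:diffusion}.

\emph{Reflection.} Let $r>\eta_2\ell$, and consider the annular cone
\[
 \Gamma=\bigl\{z:\ \eta_2\ell/8<|z|<\eta_2\ell/4,\ \ |z\cdot e|\ge|z|/2\bigr\}.
\]
It is invariant under $R$, and for large $L$ it lies in
$\{\delta\ell\le|z|\le d\}$. For $z\in\Gamma$, move $(v,q)$ by $z$ and $(v',q')$
by $Rz$. This leaves $E_1,E_2$ unchanged and replaces $r$ by $r+2z\cdot e$. The
crossed choice replaces $r$ by $r-2z\cdot e$. Maximality gives
\[
 \begin{aligned}
 a_z-b_{Rz}&\ge L\bigl[g_\lambda(r)-g_\lambda(r+2z\cdot e)\bigr]-\Psi(\ell),\\
 a_{Rz}-b_z&\ge L\bigl[g_\lambda(r)-g_\lambda(r-2z\cdot e)\bigr]-\Psi(\ell).
 \end{aligned}
\]
We have $c\ell\le|2z\cdot e|\le r/2$ and
$\Psi(\ell)\le C\eps m\ell\le C\gamma m\ell/L$. Adding the two inequalities and
using \eqref{eq:concave}, we find for large $L$
\[
 (a_z-b_z)+(a_{Rz}-b_{Rz})\ge2c\,\gamma m\ell .
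\]
Thus $a_z-b_z\ge c\gamma m\ell$ on a subset of $\Gamma$ of at least half its
measure. On this subset, \eqref{eq:lip} and Lemma~\ref{lem:mono} with $B=5m\ell$
give $J(a_z)-J(b_z)\ge c\gamma^p(m\ell)^{p-1}$. Since
$K\ge\Lambda^{-1}|z|^{-n-sp}$, the subset contributes at least $c_2\gamma^pD$ to
\eqref{eq:contact}. Together with \eqref{eq:loss}, this proves the second
inequality.
\end{proof}

\begin{proof}[Proof for $s=1$]
Here $D=m^{p-1}/\ell$. Suppose first that $|\zeta|\le\eps^{1/4}m$. For large $L$
this forces $r\le\eta_2\ell$, because otherwise $|\zeta|=Lg_\lambda'(r)\ge cm$.
By \eqref{eq:cutoff}, $|\zeta'|\le2\eps^{1/4}m$. We apply \eqref{eq:visc} at $Z$
and at $Z'$ with the other variables frozen. By \eqref{eq:flatlocal}, each
$p$-Laplacian is at most
\[
 CD\,(\eps^{1/4})^{p-1-\frac1{k-1}}\le C\eps^{(p-1)/8}D\le C\eps^\sigma D .
\]
This gives \eqref{eq:diffusion}.

Now suppose that $|\zeta|>\eps^{1/4}m$. Then $|\zeta'|$ is comparable to $|\zeta|$
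for large $L$. Freeze $\lambda$. If $r>\eta_2\ell$, let $q$ move with $v$ and let
$q'$ move with $v'$. If $r\le\eta_2\ell$, let both $q$ and $q'$ move with $v'$.
In either case $\Xi$ becomes a $C^2$ function of $(Z,Z')$ near the maximum point,
with the same first derivatives there. As a function of $(v,v')$, it is the sum
of a function $G(v-v')$ and a translate of $\psi$ in $v'$. At the maximum point,
$\nabla G=\zeta$ and $|D^2G|\le Cm/\ell$. If $r>\eta_2\ell$, then
\eqref{eq:concave} also gives $\zeta=|\zeta|e$, $|\zeta|\ge cm$ and
$D^2G\,e\cdot e\le-c\gamma m/\ell$.

Let $\Sigma(\zeta)$ be the positive square root of
$|\zeta|^{p-2}\bigl(I+(p-2)\zeta\otimes\zeta/|\zeta|^2\bigr)$. Let $O=R$ if
$r>\eta_2\ell$, and let $O=I$ otherwise. For an orthonormal basis $(e_i)$, put
$h_i=\Sigma(\zeta)e_i$ and $h_i'=\Sigma(\zeta')Oe_i$. Both velocity gradients are
nonzero, so \eqref{eq:visc} extends to the closures of the semijets. We apply the
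theorem on sums \cite[Theorem~3.2]{CIL} in the variables $Z,Z'$, evaluate its
matrix inequality on the velocity directions $(h_i,h_i')$, and let its parameter
tend to zero. This gives
\[
 \DD\le C+\sum_iD^2G\,(h_i-h_i')\cdot(h_i-h_i')+C|\zeta|^{p-2}.
\]
Since $p>1$, we have $|\zeta|^{p-2}\le C\eps^{-1/4}m^{p-2}$. As $\ell/m\le\eps$,
the last term is at most $C\eps^{3/4}D$. By \eqref{eq:cutoff},
\[
 h_i-h_i'=\Sigma(\zeta)(I-O)e_i+\xi_i,\qquad
 |\xi_i|\le C\eps^{3/4}|\zeta|^{(p-2)/2}.
\]
If $O=I$, the sum is at most $C\eps^{5/4}D$. If $O=R$, then
$\Sigma(\zeta)(I-R)e_i=2\sqrt{p-1}\,|\zeta|^{(p-2)/2}(e\cdot e_i)\,e$, and the sum
is at most
\[
 4(p-1)|\zeta|^{p-2}D^2G\,e\cdot e+C\eps^{3/4}D\le-c_2\gamma D+C\eps^{3/4}D .
\]
Since $\gamma\ge\gamma^p$ and $\sigma\le3/4$, this proves \eqref{eq:diffusion}.
\end{proof}

\section{Proof of the interior estimates}\label{sec:proofs}

\subsection{Position and velocity}

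\begin{proposition}\label{prop:space}
Let $u\in\mathcal S(M')$, and let $\beta$ satisfy \textup{(H)} or \textup{(L)}.
Then \eqref{eq:space} holds in $Q_{\varrho'}$ for every $\varrho'\in(1/2,3/4)$.
\end{proposition}
\begin{proof}
We first work under the assumptions of Section~\ref{sec:max}. Choose
$\eta_3\le c_2/(2C_1)$, and suppose that \eqref{eq:S} holds. We combine
\eqref{eq:transport}, \eqref{eq:diffusion} and the bound
$\eps^\sigma\le L^{-\sigma}\lambda^\theta\gamma^p$. The result is
\[
 \tfrac12c_2\le C_2L^{-\sigma}\quad\text{if }r>\eta_2\ell,\qquad\qquad
 c_1\eta_3\le C_2L^{-\sigma}\quad\text{if }r\le\eta_2\ell .
\]
Both inequalities fail for a large $L$ that depends only on the stated
parameters. We fix such an $L$. Then $S\le0$.

Let $Z,Z'\in Q_{\varrho'}$ be distinct, with $t=t'$, and put
\[
 \lambda=|v-v'|+|x-x'|^{1/(1+\alpha)}.
\]
Since $|u|\le M$, we may assume that $\lambda$ is small. From
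$\alpha_\theta+\theta\le\alpha$ we get
$|y|\le C\lambda^{1+\alpha-\alpha_\theta}\le C\ell$. Take $q=v+y$ and $q'=v'$.
Then $\psi(t,x',q')=0$, $E_2=0$, $E_1\le C$ and $r\le C\lambda$. Therefore
$u(Z)-u(Z')\le\Phi\le C\lambda^\beta$. Exchanging $Z$ and $Z'$ gives
\eqref{eq:space}.

This proves the proposition in case (H). In case (L), the exponent $1/2$
satisfies (H). Applying that case with the larger radius $\varrho$ gives
\eqref{eq:prior}, and the argument above applies.
\end{proof}

\subsection{Continuity along characteristics}

\begin{lemma}\label{lem:time}
Let $u\in\mathcal S(M')$, let $\beta$ satisfy \textup{(H)} or \textup{(L)}, and
assume that $\beta(p-1)<sp$. For $Z_0\in Q_{9/16}$ and $0<\tau\le c$,
\[
 |u(t_0+\tau,x_0+\tau v_0,v_0)-u(Z_0)|\le C\tau^{\beta/\alpha}.
\]
\end{lemma}
\begin{proof}
Put $\ell=(2\tau)^{1/\alpha}$, $t_1=t_0+\ell^\alpha$ and $X=x-x_0-(t-t_0)v_0$. For
small $\tau$, the set
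\[
 \{t_0\le t<t_1,\ |X|\le2\ell^{1+\alpha},\ |v-v_0|\le2\ell\}
\]
lies in $Q_{19/32}$. On this set, and for $\epsilon>0$, define
\[
 \varphi=u(Z_0)+A\ell^\beta\Bigl(1+\frac{|v-v_0|^k}{\ell^k}
 +\frac{|X|^2}{\ell^{2+2\alpha}}+B\,\frac{t-t_0}{\ell^\alpha}\Bigr)
 +\frac{\epsilon}{t_1-t}.
\]
We use Proposition~\ref{prop:space} in $Q_{5/8}$. It shows that the oscillation of
$u$ on each time slice of the set is at most $C\ell^\beta$. Fix $A$ larger than
this constant $C$.

Suppose that $u-\varphi$ has a positive maximum at a point $Z$. Then $t>t_0$ and
$u(Z)>-M$. Comparison with the center of the same time slice gives
$|v-v_0|\le\ell$ and $|X|\le\ell^{1+\alpha}$. So $Z$ is an interior point. Since
$\Tr X=v-v_0$, we have
\[
 \Tr\varphi(Z)\ge A(B-2)\ell^{\beta-\alpha}.
\]
The diffusion term in \eqref{eq:visc} is at least
$-C\ell^{\beta(p-1)-sp}=-C\ell^{\beta-\alpha}$, with $C$ independent of $B$. For
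$s=1$ this follows from \eqref{eq:flatlocal}. For $s<1$, we use
Lemma~\ref{lem:flat} on $|z|<\ell$. On $|z|\ge\ell$, we use
$|u(Z)-u(Z+z)|\le C|z|^\beta$ together with $\beta(p-1)<sp$.

Since $\ell^{\beta-\alpha}\ge1$, this contradicts \eqref{eq:visc} for large $B$.
Hence $u\le\varphi$. We let $\epsilon\to0$ and evaluate at $t=t_0+\tau$, $X=0$,
$v=v_0$. This gives the upper bound. The same argument for $-u$ gives the lower
bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $u_j$ be given by Proposition~\ref{prop:approx}. By
Proposition~\ref{prop:space}, each $u_j$ satisfies \eqref{eq:space} in $Q_{5/8}$,
with a constant independent of $j$.

Suppose that $\beta(p-1)<sp$. Let $Z,Z'\in Q_{1/2}$, with $|t-t'|$ small. The
point $(t,x'+(t-t')v',v')$ lies in $Q_{9/16}$. It is on the same characteristic
as $Z'$, and it has the same time as $Z$. Lemma~\ref{lem:time} and
\eqref{eq:space} therefore give \eqref{eq:full} for $u_j$. When $|t-t'|$ is not
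small, \eqref{eq:full} follows from $|u_j|\le M$.

Every sufficiently small $\beta>0$ satisfies (H) and $\beta(p-1)<sp$. Hence the
$u_j$ are equicontinuous in $Q_{1/2}$. Since they converge to $u$ in $L^2$, they
converge uniformly to a continuous representative of $u$. Both estimates pass to
the limit.
\end{proof}

\section{Sharpness of the exponents}\label{sec:sharp}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Set
\[
 \rho(x,v)=\bigl(|v|^2+|x|^{2/(1+\beta)}\bigr)^{1/2},\qquad
 u=\min\{\rho^{\beta'},2\}.
\]
In $Q_1$ we have $u=\rho^{\beta'}$, so $u$ has the stated values on $\{x=0\}$ and
on $\{v=0\}$. The function $\rho$ is $1$-Lipschitz in $v$, so
\[
 |u(Z)-u(Z+z)|\le\min\{|z|^{\beta'},2\}.
\]
Since $\beta'>s$, the function $u$ lies in the required energy space. Since
$\beta'(p-1)>sp$, the integral defining $\LL u$ converges absolutely and is
bounded.

For $x\ne0$, using $|v|\le\rho$, $|x|\le\rho^{1+\beta}$ and $\beta<1$, we obtain
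\[
 |v\cdot\nabla_xu|\le C\rho^{\beta'-2}\,|v|\,|x|^{\frac{1-\beta}{1+\beta}}
 \le C\rho^{\beta'-\beta}\le C\qquad\text{in }Q_1 .
\]
Hence $f=v\cdot\nabla_xu+\LL u$ is bounded in $Q_1$. Integration by parts in $x$
and the evenness of $K$ show that $u$ is a weak solution of \eqref{eq:main}.
\end{proof}

\end{document}
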